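\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em}

\begin{document}

\title{\bfseries On the cost of connectivity in weighted domination\\ and node-weighted Steiner problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a connected graph $G$ with maximum degree $\Delta$ and nonnegative vertex weights $w$, let $\gamma_c(G,w)$ be the least weight of a connected dominating set, and let $\gamma_c^*(G,w)$ be its fractional relaxation. Alon showed that, for unweighted graphs of given minimum degree, connectivity changes only the additive constant in the classical logarithmic bound for domination. We prove a bound of this kind for every graph and every weighting:
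\[
\gamma_c(G,w)\le(\log\Delta+4)\,\gamma_c^*(G,w).
\]
A set meeting the bound can be found in polynomial time. This improves the ratio $(1.35+\varepsilon)\log n$ of Guha and Khuller from 1999, and it is optimal up to an additive $O(\log\log\Delta)$ unless $\mathrm P=\mathrm{NP}$. The same method approximates node-weighted Steiner tree and Steiner forest with terminal set $T$ within $\log\min\{\Delta,|T|\}+O(1)$, again with the optimal leading constant. We also show that every $k$-connected graph has a fractional packing of connected dominating sets of size $k/(\log\Delta+4)$, which is asymptotically sharp, and we solve the weighted form of Alon's problem on $\gamma_c-\gamma$ asymptotically.

\smallskip
\noindent\textbf{Keywords:} connected domination, vertex weights, node-weighted Steiner tree, fractional packing, approximation algorithm

\noindent\textbf{2020 Mathematics Subject Classification:} 05C69, 05C72, 68W25, 90C27
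\end{abstract}

\section{Introduction}

We work with finite simple graphs. Throughout, $G$ is a connected graph with vertex set $V$, order $n\ge2$ and maximum degree at most $\Delta$, and $\log$ is the natural logarithm. We write $N(v)$ and $N[v]$ for the open and closed neighborhoods of a vertex $v$. For $L\subseteq V$, put $N[L]=\bigcup_{v\in L}N[v]$, and let $G[L]$ be the subgraph induced by $L$. Components are identified with their vertex sets. A vertex cut is a set $B$ for which $G-B$ is disconnected. For $w\colon V\to[0,\infty)$, put $w(L)=\sum_{v\in L}w_v$. In algorithmic statements the weights are rational.

A set $C\subseteq V$ is dominating if $N[C]=V$, and it is a connected dominating set if also $G[C]$ is connected. The least weights of such sets are denoted by $\gamma(G,w)$ and $\gamma_c(G,w)$. For unit weights we write $\gamma(G)$ and $\gamma_c(G)$. A basic question of the subject is how much the connectivity requirement costs. A graph of minimum degree at least $k$ has $\gamma(G)\le\frac n{k+1}(\log(k+1)+1)$. Improving a result of Caro, West and Yuster \cite{CWY}, Alon showed that connectivity affects only the additive constant in this bound.

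\begin{theorem}[Alon \cite{Alon}]\label{thm:alon}
If $G$ has minimum degree at least $k$, then $\gamma_c(G)\le\frac n{k+1}\bigl(\log(k+1)+4\bigr)-2$.
\end{theorem}

Alon also asked for the largest value of $\gamma_c(G)-\gamma(G)$ over these graphs. Li and Zhou \cite{LiZhou} answered this asymptotically. In particular, the value is $(1+o(1))\frac n{k+1}\log\log(k+1)$ when $k$ and $n/k$ tend to infinity. Thus, without weights, one may first dominate and then connect at a lower-order cost.

With weights the picture has been less complete. The greedy algorithm finds a dominating set whose weight is at most $\log(\Delta+1)+1$ times the fractional optimum \cite{Lovasz,Chvatal}. For connected domination, a ratio $\log\Delta+O(1)$ is known for unit weights \cite{GK98,Ruan}. For general weights, the best ratios we know of are $(1.35+\varepsilon)\log n$, due to Guha and Khuller \cite{GK99}, and $2\log\Delta+O(1)$, due to Zhou et al.\ \cite{ZhouEtAl}. On the other side, for some absolute constant $c$ and all large $\Delta$, it is NP-hard to achieve the ratio $\log\Delta-c\log\log\Delta$ \cite{CC}.

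The same gap appears in the node-weighted Steiner tree problem, which asks for a lightest connected vertex set containing a given set $T$ of terminals. Klein and Ravi \cite{KR} obtained the ratio $2\log|T|$, also for Steiner forests. Guha and Khuller \cite{GK99} lowered it to $(1.35+\varepsilon)\log|T|$ for trees and to about $1.61\log|T|$ for a class of problems that includes forests. Set cover is a special case \cite{KR}, so the ratio $(1-\varepsilon)\log|T|$ is NP-hard \cite{DS}. These results leave the following question.

\begin{problem}\label{prob}
With vertex weights, does connectivity raise the leading constant of the logarithmic ratio above~$1$?
\end{problem}

We show that it does not. A connected dominating set meets every vertex cut. Accordingly, call $x\colon V\to[0,\infty)$ a \emph{fractional connected dominating set} if $x(V)\ge1$ and $x(B)\ge1$ for every vertex cut $B$. Let $\gamma_c^*(G,w)$ be the minimum of $\sum_vx_vw_v$ over all such $x$. Then $\gamma_c^*(G,w)\le\gamma_c(G,w)$.

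\begin{theorem}\label{thm:main}
For every $w\colon V\to[0,\infty)$,
\[
\gamma_c(G,w)\le(\log\Delta+4)\,\gamma_c^*(G,w).
\]
A connected dominating set whose weight meets this bound can be found by a deterministic polynomial-time algorithm.
\end{theorem}

For the Steiner problems, we are given pairs of distinct terminals, and $T$ is the set of all terminals. A \emph{solution} is a set $Y\supseteq T$ such that each pair lies in one component of $G[Y]$. This is the Steiner forest problem, and the Steiner tree problem is the case in which all pairs from $T$ are given. Every solution contains $T$, so we assume as usual that $w$ vanishes on $T$. A \emph{fractional Steiner tree} is a function $x\colon V\to[0,\infty)$ with $x(B)\ge1$ for every $B\subseteq V\setminus T$ that separates two terminals.

\begin{theorem}\label{thm:steiner}
Let $D=\min\{\Delta,|T|\}$. There are deterministic polynomial-time algorithms that find
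\begin{enumerate}
\item for node-weighted Steiner tree, a solution of weight at most $(\log D+4)\sum_vx_vw_v$ for every fractional Steiner tree $x$;
\item for node-weighted Steiner forest, a solution of weight at most $\log D+6$ times the optimum.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:main} has extremal consequences. Let $p(G)$ be the maximum of $\sum_Cy_C$ over all nonnegative weightings $y$ of the connected dominating sets with $\sum_{C\ni v}y_C\le1$ for every $v$. Censor-Hillel, Ghaffari and Kuhn \cite{CGK} proved that $p(G)=\Omega(k/\log n)$ for $k$-connected graphs, and that this order is best possible. Ene, Korula and Vakilian \cite{EKV} derived such a bound from linear programming. Dragani\'c and Krivelevich \cite{DK} obtained the sharp value $(1+o(1))k/\log k$ for pseudorandom $k$-regular graphs, even with disjoint sets. For $p(G)$ we obtain the sharp constant in general.

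\begin{corollary}\label{cor:packing}
If $G$ is $k$-connected, then $\gamma_c(G,w)\le\frac{\log\Delta+4}{k}\,w(V)$ for every $w$, and
\[
p(G)\ge\frac{k}{\log\Delta+4}.
\]
\end{corollary}

In the weighted form of Alon's problem, minimum degree must be replaced by connectivity, since a cut vertex may carry all the weight. Let $W(k,\Delta)$ be the supremum of $\gamma_c(G,w)-\gamma(G,w)$ over all $k$-connected graphs of maximum degree at most $\Delta$ and all $w$ with $w(V)=1$. Let $P(k,\Delta)$ be the infimum of $p(G)$ over the same graphs.

\begin{theorem}\label{thm:sharp}
For every $\varepsilon\in(0,1)$ there is $K=K(\varepsilon)$ such that, for all positive integers $k$ and $\Delta$ with $K\log\Delta\le k\le\Delta/3$,
\[
(1-\varepsilon)\frac{\log\Delta}{k}<W(k,\Delta)\le\frac{\log\Delta+4}{k}
\quad\text{and}\quad
\frac{k}{\log\Delta+4}\le P(k,\Delta)<\frac{k}{(1-\varepsilon)\log\Delta}.
\]
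\end{theorem}

So the $\log\log$ of the unweighted problem becomes a full logarithm. Domination and connection can each cost $\log\Delta$, and Theorem \ref{thm:main} says that these two costs need not be added. Corollary \ref{cor:packing} concerns fractional packings only. We do not obtain its analogue for disjoint sets, where Censor-Hillel et al.\ \cite{CGGHK} proved the bound $\Omega(k/\log^2n)$.

The earlier weighted algorithms buy a vertex together with the paths that attach it, and pay a logarithmic factor on both. We first buy single vertices, guided by a potential that estimates the cost of finishing within a factor $2$, and we buy all attachments at the end. The potential is an integral over thresholds, and buying $v$ loses at most $w_v$ in this integral. That loss is what becomes the additive constant.

Several ingredients are known. Greedy improvement of a constant-factor estimate is Zelikovsky's relative greedy method \cite{Zelikovsky}. Counting components together with undominated vertices goes back to the unweighted algorithms \cite{GK98,Ruan}. The growth process in Section \ref{sec:steiner} adapts the moat growing of \cite{AKR,GW}, with fixed lifetimes as in \cite{KLSZ}. The construction in Section \ref{sec:lower} attaches cliques to a random set system, as does that of \cite{LiZhou}.

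\section{Two combinatorial ingredients}

The first ingredient is the greedy procedure. Let $F\colon2^V\to[0,\infty)$ be nonincreasing, and put
\[
g_S(v)=F(S)-F(S\cup\{v\}).
\]
Start with $S=\emptyset$. While some $v\notin S$ satisfies $w_v<2g_S(v)$, add to $S$ such a vertex with the least ratio $w_v/g_S(v)$. We call the final set the \emph{greedy set} of $F$. No submodularity is assumed.

\begin{lemma}\label{lem:greedy}
Let $x\colon V\to[0,\infty)$, $\Lambda=\sum_vx_vw_v$, $a\ge0$ and $D\ge1$. Suppose that
\begin{align}
F(S)&\le a\Lambda+\sum_{v\notin S}x_vg_S(v)\quad\text{for every }S\subseteq V,\label{eq:F1}\\
F(\emptyset)&\le(a+D)\Lambda.\label{eq:F2}
\end{align}
Then the greedy set $S$ satisfies $w(S)+2F(S)\le\bigl(\log(2D)+2a+1\bigr)\Lambda$.
\end{lemma}

\begin{proof}
If $\Lambda=0$, then $F$ vanishes and $S=\emptyset$. So let $\Lambda>0$, and define the nonincreasing function
\[
\psi(y)=\begin{cases}2,&0\le y\le(a+\frac12)\Lambda,\\[2pt]
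\dfrac{\Lambda}{y-a\Lambda},&y>(a+\frac12)\Lambda.\end{cases}
\]
Consider a step that adds $v$ to the current set $S$, and let $r=w_v/g_S(v)<2$. The choice of $v$ gives $rg_S(v')\le w_{v'}$ for every $v'\notin S$. By \eqref{eq:F1}, $r(F(S)-a\Lambda)\le\Lambda$. Hence $r\le\psi(F(S))$, and
\[
w_v=r\,g_S(v)\le\int_{F(S\cup\{v\})}^{F(S)}\psi(y)\,dy.
\]
For the final set $S$ we have $g_S(v)\le w_v/2$ for every $v\notin S$. So \eqref{eq:F1} gives $F(S)\le(a+\frac12)\Lambda$, and therefore $2F(S)=\int_0^{F(S)}\psi(y)\,dy$. Adding these estimates and using \eqref{eq:F2}, we obtain
\[
w(S)+2F(S)\le\int_0^{(a+D)\Lambda}\psi(y)\,dy=(2a+1)\Lambda+\Lambda\log(2D).\qedhere
\]
\end{proof}

The procedure does not use $x$, so the bound holds for every $x$ satisfying the hypotheses.

The second ingredient measures how far a set is from being a connected dominating set. The \emph{pieces} of $L\subseteq V$ are the components of $G[L]$ and the singletons $\{y\}$ with $y\notin N[L]$. They are pairwise disjoint. Let $u(L)$ be their number. Since $n\ge2$, we have $u(L)\ge1$, with equality exactly when $L$ is a connected dominating set. For $v\notin L$, let $j_L(v)$ be the number of pieces of $L$ that meet $N[v]$.

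\begin{lemma}\label{lem:pieces}
Let $L\subseteq V$.
\begin{enumerate}
\item For $v\notin L$, we have $1\le j_L(v)\le\Delta+1$ and $u(L\cup\{v\})=u(L)-j_L(v)+1$. In particular, $u$ is nonincreasing.
\item If $x$ is a fractional connected dominating set, then $u(L)-1\le\sum_{v\notin L}x_vj_L(v)$.
\item If $u(L\cup A)<u(L)$, then $u(L\cup X)<u(L)$ for some $X\subseteq A$ with $|X|\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Either $v$ has a neighbor in $L$, or $\{v\}$ is a piece. So $j_L(v)\ge1$, and $j_L(v)\le|N[v]|\le\Delta+1$. Adding $v$ replaces the pieces that meet $N[v]$ by one component and leaves the other pieces unchanged.

(ii) We may assume $u(L)\ge2$. For a piece $R$, let $B_R=\{v\notin L:N[v]\cap R\ne\emptyset\}$. If $R$ is a component of $G[L]$, then $B_R=N[R]\setminus R$. Every other piece is disjoint from $N[R]$, so $B_R$ is a vertex cut. If $R=\{y\}$ with $y\notin N[L]$, then $B_R=N[y]$. This set either equals $V$ or contains the vertex cut $N(y)$. In all cases $x(B_R)\ge1$. Summing over $R$ gives $u(L)\le\sum_{v\notin L}x_vj_L(v)$.

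(iii) We may assume $A\cap L=\emptyset$. If $j_L(v)\ge2$ for some $v\in A$, take $X=\{v\}$. So suppose that, for each $v\in A$, the set $N[v]$ meets exactly one piece $R(v)$ of $L$.

Suppose that $v,v'\in A$ are adjacent and $R(v)\ne R(v')$. Then $R(v')$ is still a piece of $L\cup\{v\}$, and $N[v']$ meets both this piece and the component containing $v$. By (i), we may take $X=\{v,v'\}$.

It remains to rule out the case in which $R(v)=R(v')$ for all adjacent $v,v'\in A$. Label each $v\in A$ by $R(v)$, and each vertex of $L$ by its component in $G[L]$. Adjacent vertices of $L\cup A$ have equal labels, so each component of $G[L\cup A]$ has a single label. Every component of $G[L]$ occurs as a label. A piece $\{y\}$ with $y\notin N[L]$ occurs as a label if $y\in N[A]$, and otherwise it remains a piece of $L\cup A$. Hence $u(L\cup A)\ge u(L)$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

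For $\theta\ge0$, let $V_\theta=\{v\in V:w_v\le\theta\}$. For $S\subseteq V$, define
\[
F(S)=\int_0^\infty\bigl(u(S\cup V_\theta)-1\bigr)\,d\theta.
\]
The integrand is a step function that vanishes once $V_\theta=V$. So $F(S)$ is finite and can be computed in polynomial time. By Lemma \ref{lem:pieces}(i), $F$ is nonincreasing.

\begin{proposition}\label{prop:complete}
Every $S\subseteq V$ can be extended in polynomial time to a connected dominating set of weight at most $w(S)+2F(S)$.
\end{proposition}

\begin{proof}
Let $\theta_0=0$, let $\theta_1<\dots<\theta_m$ be the positive values of $w$, and put $u_i=u(S\cup V_{\theta_i})$. Then $u_m=1$, and summation by parts gives
\[
F(S)=\sum_{i=1}^m\theta_i(u_{i-1}-u_i).
\]
Start with $C=S$, and run stages $i=0,1,\dots,m$. During stage $i$ we keep $S\subseteq C\subseteq S\cup V_{\theta_i}$. Thus $u(C)\ge u(C\cup V_{\theta_i})=u_i$. While $u(C)>u_i$, Lemma \ref{lem:pieces}(iii) provides at most two vertices of $V_{\theta_i}$ whose addition lowers $u(C)$, and we add them. The stage ends with $u(C)=u_i$.

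Stage $0$ adds no weight. Stage $i\ge1$ has at most $u_{i-1}-u_i$ steps, each of weight at most $2\theta_i$. So the added weight is at most $2F(S)$. At the end $u(C)=1$, so $C$ is a connected dominating set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $x$ be a fractional connected dominating set with $\Lambda=\sum_vx_vw_v=\gamma_c^*(G,w)$. Fix $S\subseteq V$. A vertex $v\notin S$ lies outside $S\cup V_\theta$ exactly when $\theta<w_v$. So Lemma \ref{lem:pieces}(i) gives
\begin{equation}\label{eq:gain}
g_S(v)=\int_0^{w_v}\bigl(j_{S\cup V_\theta}(v)-1\bigr)\,d\theta\le\Delta w_v.
\end{equation}
Apply Lemma \ref{lem:pieces}(ii) to $S\cup V_\theta$ and integrate over $\theta$. We obtain
\[
F(S)\le\sum_{v\notin S}x_v\int_0^{w_v}j_{S\cup V_\theta}(v)\,d\theta
=\sum_{v\notin S}x_v\bigl(g_S(v)+w_v\bigr)
\le\Lambda+\sum_{v\notin S}x_vg_S(v).
\]
This is \eqref{eq:F1} with $a=1$. Together with \eqref{eq:gain}, it gives $F(\emptyset)\le(1+\Delta)\Lambda$, which is \eqref{eq:F2} with $D=\Delta$.

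Compute the greedy set $S$ of $F$, and extend it by Proposition \ref{prop:complete}. By Lemma \ref{lem:greedy}, the resulting connected dominating set has weight at most
\[
w(S)+2F(S)\le(\log\Delta+\log2+3)\Lambda\le(\log\Delta+4)\,\gamma_c^*(G,w).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:steiner}}\label{sec:steiner}

Here attachments may be long paths. We therefore replace the sets $S\cup V_\theta$ by sets that grow outward from the terminals.

\subsection{The growth process}

Give each terminal $s$ a \emph{lifetime} $d(s)$, which does not depend on $S$. For Theorem \ref{thm:steiner}(i), put $d(s)=\infty$. For Theorem \ref{thm:steiner}(ii), let $d(s)$ be the maximum, over the given pairs $\{s,t\}$, of the least weight of a path from $s$ to $t$. We say that $s$ is \emph{alive} at time $\theta$ if $\theta<d(s)$.

For $S\subseteq V$, define increasing sets $L_\theta=L_\theta(S)$, $\theta\ge0$, as follows. Start with
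\[
L_0=S\cup\{v:w_v=0\}\supseteq T.
\]
A component of $G[L_\theta]$ is \emph{active} if it contains a terminal that is alive at time $\theta$. A vertex $v\notin L_\theta$ is \emph{exposed} at time $\theta$ if it has a neighbor in an active component. It enters the set at the moment when the total time for which it has been exposed reaches $w_v$. This time accumulates at rate $1$, however many active components are adjacent to $v$.

Let $\alpha_S(\theta)$ be the number of active components. For $v\notin L_\theta$, let $j_{S,\theta}(v)$ be the number of active components adjacent to $v$. For $v\in L_\theta$, put $j_{S,\theta}(v)=0$. With $z_+=\max\{z,0\}$, define
\[
F(S)=\int_0^\infty\bigl(\alpha_S(\theta)-1\bigr)_+\,d\theta.
\]
If the lifetimes are finite, then $\alpha_S(\theta)=0$ for large $\theta$. If they are infinite, then some vertex is exposed until $L_\theta=V$, so $\alpha_S(\theta)=1$ for $\theta\ge w(V)$. Hence $F(S)$ is finite. The state changes only when a vertex enters or a lifetime expires, so the process can be simulated in polynomial time.

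\begin{lemma}\label{lem:alive}
If a given pair $\{s,t\}$ is not contained in one component of $G[L_\theta]$, then $s$ and $t$ are alive at time $\theta$. Consequently, $L_\theta$ is a solution for all large $\theta$.
\end{lemma}

\begin{proof}
This is clear for infinite lifetimes. Otherwise, let $R$ be a lightest path from $s$ to $t$, and let $\ell\le\min\{d(s),d(t)\}$ be its weight. It suffices to show that $s$ and $t$ lie in one component of $G[L_\ell]$. Suppose not. At each time $\theta<\ell$, the component of $s$ is active, and the first vertex of $R$ outside this component is exposed. So the vertices of $R$ accumulate a total exposure of at least $\ell$ by time $\ell$. No vertex is exposed for longer than its weight. Hence every vertex of $R$ lies in $L_\ell$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:gain}
The function $F$ is nonincreasing. For all $S\subseteq V$ and $v\notin S$,
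\[
\int_0^\infty j_{S,\theta}(v)\,d\theta\le\min\{g_S(v)+w_v,\;Dw_v\}.
\]
\end{lemma}

\begin{proof}
Put $S'=S\cup\{v\}$ and $L'_\theta=L_\theta(S')$. We claim that $L_\theta\subseteq L'_\theta$ for all $\theta$. This holds at time $0$. Suppose that it first fails at time $\theta$, and let $y\in L_\theta\setminus L'_\theta$. At every earlier time, each active component for $S$ lies in an active component for $S'$. So $y$ is exposed for $S'$ whenever it is exposed for $S$. Its exposure for $S'$ has thus reached $w_y$ by time $\theta$, a contradiction.

Therefore $L_\theta\cup\{v\}\subseteq L'_\theta$. The terminals alive at time $\theta$ are the same in both processes. The $j_{S,\theta}(v)$ active components adjacent to $v$ lie in one component of $G[L'_\theta]$. Hence
\[
\bigl(\alpha_{S'}(\theta)-1\bigr)_+\le\bigl(\alpha_S(\theta)-1\bigr)_+-\bigl(j_{S,\theta}(v)-1\bigr)_+.
\]
Integration gives $g_S(v)\ge\int_0^\infty(j_{S,\theta}(v)-1)_+\,d\theta\ge0$. Finally, $j_{S,\theta}(v)$ is positive only while $v$ is exposed, which lasts for a total time of at most $w_v$. Since $j_{S,\theta}(v)\le\min\{\Delta,|T|\}=D$, both bounds follow.
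\end{proof}

\subsection{Completing a partial solution}

\begin{proposition}\label{prop:complete2}
For every $S\subseteq V$, a solution of weight at most $w(S)+2F(S)$ can be found in polynomial time.
\end{proposition}

\begin{proof}
Run the process to its end. By Lemma \ref{lem:alive}, the final set is a solution. List the vertices that entered after time $0$ in order of entry, breaking ties arbitrarily. Scan the list in reverse, and delete each vertex whose deletion leaves a solution. Let $X$ be the set of listed vertices that survive. Then $L_0\cup X$ is a solution of weight $w(S)+w(X)$.

Let $e(\theta)$ be the number of vertices of $X$ that are exposed at time $\theta$. Each $v\in X$ is exposed for a total time of exactly $w_v$, so $w(X)=\int_0^\infty e(\theta)\,d\theta$. It suffices to prove that
\begin{equation}\label{eq:exposed}
e(\theta)\le2\bigl(\alpha_S(\theta)-1\bigr)_+.
\end{equation}
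Fix $\theta$ with $e(\theta)>0$. Obtain $H$ from $G[L_\theta\cup X]$ by contracting each component of $G[L_\theta]$ to a node. Let $A$ be the set of nodes that come from active components, so that $|A|=\alpha_S(\theta)\ge1$.

Let $v\in X\setminus L_\theta$. When $v$ was scanned, all of $L_\theta\cup X$ was still present. So $L_\theta\cup X$ is a solution, while $(L_\theta\cup X)\setminus\{v\}$ is not. Thus $v$ separates some given pair in $G[L_\theta\cup X]$. The two terminals of this pair lie in different components of $G[L_\theta]$, and these are active by Lemma \ref{lem:alive}. Hence there are two nodes of $A$ in one component of $H$ such that every path between them contains $v$.

For each exposed $v\in X$, choose one edge of $H$ from $v$ to $A$. These $e(\theta)$ edges form disjoint stars. Extend them to a maximal spanning forest of $H$, and then repeatedly delete nodes outside $A$ of degree at most $1$. Paths between nodes of $A$ are not affected. So every $v\in X\setminus L_\theta$ survives, and hence so does every chosen edge.

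Suppose that the remaining forest has $b$ nodes outside $A$. It has at most $|A|+b-1$ edges, and each of these $b$ nodes has degree at least $2$. So the degrees of the nodes of $A$ sum to at most $2(|A|+b-1)-2b=2(|A|-1)$. Each chosen edge contributes to this sum, which proves \eqref{eq:exposed}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:steiner}}

In both cases the algorithm computes the greedy set of $F$ and applies Proposition \ref{prop:complete2}. It remains to verify the hypotheses of Lemma \ref{lem:greedy}. Fix $S\subseteq V$, and recall that $j_{S,\theta}(v)=0$ for $v\in S$.

\begin{proof}[Proof of Theorem \ref{thm:steiner}(i)]
Let $x$ be a fractional Steiner tree and $\Lambda=\sum_vx_vw_v$. Suppose that $\alpha_S(\theta)\ge2$, and let $R$ be an active component. The set $N[R]\setminus R$ is disjoint from $L_\theta\supseteq T$. It separates the terminals in $R$ from those in another active component, so $x(N[R]\setminus R)\ge1$. Summing over $R$, we see that for every $\theta$,
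\[
\bigl(\alpha_S(\theta)-1\bigr)_+\le\sum_{v\notin S}x_vj_{S,\theta}(v).
\]
Integrate and apply Lemma \ref{lem:gain}. This gives
\[
F(S)\le\Lambda+\sum_{v\notin S}x_vg_S(v)\quad\text{and}\quad F(\emptyset)\le D\Lambda.
\]
By Lemma \ref{lem:greedy} with $a=1$, the output has weight at most $(\log(2D)+3)\Lambda\le(\log D+4)\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:steiner}(ii)]
Let $O$ be an optimal solution, let $x$ be its indicator function, and put $\Lambda=w(O)$. Let $O_1,\dots,O_m$ be the components of $G[O]$. A terminal $s\in O_i$ has all its partners in $O_i$, so $d(s)\le w(O_i)$.

Let $R$ be an active component at time $\theta$. It contains a terminal that is alive, and this terminal lies in some $O_i$ with $w(O_i)>\theta$. Since $G[O_i]$ is connected, either $O_i\subseteq R$, or some vertex of $O_i\setminus L_\theta$ has a neighbor in $R$. Each $O_i$ is contained in at most one active component. Therefore
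\[
\alpha_S(\theta)\le\bigl|\{i:w(O_i)>\theta\}\bigr|+\sum_{v\in O\setminus S}j_{S,\theta}(v).
\]
The first term on the right integrates to $\Lambda$. By Lemma \ref{lem:gain},
\[
F(S)\le2\Lambda+\sum_{v\notin S}x_vg_S(v)\quad\text{and}\quad F(\emptyset)\le(D+1)\Lambda.
\]
By Lemma \ref{lem:greedy} with $a=2$, the output has weight at most $(\log(2D)+5)\Lambda\le(\log D+6)\Lambda$.
\end{proof}

\section{The construction for Theorem \ref{thm:sharp}}\label{sec:lower}

\subsection{Parameters}

Fix $\varepsilon\in(0,1)$, and suppose that $K\log\Delta\le k\le\Delta/3$. Then $\Delta\ge3$, so $\Delta>k>K$. We take $K$ sufficiently large in terms of $\varepsilon$. Put
\[
\eta=\frac\varepsilon2,\qquad q=\Bigl\lceil\frac1\eta\Bigr\rceil,\qquad
m=\Bigl\lfloor\frac\Delta2\Bigr\rfloor,\qquad
h=\bigl\lfloor(1-\eta)(q-1)\log\Delta\bigr\rfloor,
\]
and let $Q=\{1,\dots,k\}\times\{1,\dots,q\}$.

\begin{lemma}\label{lem:sets}
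There are $k$-subsets $A_1,\dots,A_m$ of $Q$ such that no set of at most $h$ elements meets all of them.
\end{lemma}

\begin{proof}
Choose the sets independently and uniformly at random. Put $y=\frac{h}{(q-1)k}$, so that $y\le(1-\eta)\frac{\log\Delta}k\le\frac1K$. For a fixed $h$-subset $X$ of $Q$,
\[
\Pr(A_i\cap X=\emptyset)=\prod_{r=0}^{k-1}\Bigl(1-\frac h{qk-r}\Bigr)\ge(1-y)^k\ge\exp\Bigl(-\frac{ky}{1-y}\Bigr)\ge\Delta^{-1+\eta/2},
\]
where the last step uses $K\ge2/\eta$. So the probability that some $h$-subset meets every $A_i$ is at most
\[
(qk)^h\exp\bigl(-m\Delta^{-1+\eta/2}\bigr)\le\exp\Bigl(q\log\Delta\cdot\log(q\Delta)-\tfrac13\Delta^{\eta/2}\Bigr).
\]
This is less than $1$ when $K$, and hence $\Delta$, is large.
\end{proof}

\subsection{Building the graph}

Let $A_{m+1},\dots,A_{m+q}$ be the columns $\{1,\dots,k\}\times\{c\}$ of $Q$. Make each column a clique, and make each row $\{r\}\times\{1,\dots,q\}$ a path. For each $i\le m+q$, add a new clique $Z_i$ of order $k$ and a perfect matching between $Z_i$ and $A_i$. Call the resulting graph $G_0$. Give weight $\frac1{qk}$ to each vertex of $Q$ and weight $0$ to all other vertices. The total weight is $1$.

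\begin{proposition}\label{prop:construction}
The graph $G_0$ is $k$-connected and has maximum degree at most $\Delta$. Moreover,
\[
\gamma(G_0,w)=0\quad\text{and}\quad\gamma_c(G_0,w)>(1-\varepsilon)\frac{\log\Delta}k.
\]
\end{proposition}

\begin{proof}
A vertex of $Z_i$ has degree $k$. A vertex of $Q$ has degree at most $(k+1)+(m+1)\le\frac56\Delta+2\le\Delta$.

Delete fewer than $k$ vertices. Some row stays intact, and every remaining vertex of $Q$ lies in this row or is adjacent to it. For each $i$, some matching edge between $Z_i$ and $A_i$ stays intact, and the rest of $Z_i$ is a clique. So the remaining graph is connected.

The union of the cliques $Z_i$ is a dominating set of weight $0$. Each $A_i$ is a vertex cut, so a connected dominating set meets every $A_i$. By Lemma \ref{lem:sets}, it contains at least $h+1$ vertices of $Q$. Hence
\[
\gamma_c(G_0,w)\ge\frac{h+1}{qk}>(1-\eta)\Bigl(1-\frac1q\Bigr)\frac{\log\Delta}k\ge(1-\varepsilon)\frac{\log\Delta}k.\qedhere
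\]
\end{proof}

\section{Proofs of Corollary \ref{cor:packing} and Theorem \ref{thm:sharp}}

By linear programming duality, every graph $G$ satisfies
\begin{equation}\label{eq:dual}
p(G)=\min\bigl\{w(V):w\ge0,\ \gamma_c(G,w)\ge1\bigr\}.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:packing}]
In a $k$-connected graph, $V$ and all vertex cuts have at least $k$ vertices. So the constant function $1/k$ is a fractional connected dominating set, and $\gamma_c^*(G,w)\le w(V)/k$. Theorem \ref{thm:main} now gives the first bound. In particular, $\gamma_c(G,w)\ge1$ implies $w(V)\ge k/(\log\Delta+4)$, and the second bound follows from \eqref{eq:dual}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
The upper bound on $W(k,\Delta)$ and the lower bound on $P(k,\Delta)$ follow from Corollary \ref{cor:packing}. For the other two bounds, take $G_0$ and $w$ from Proposition \ref{prop:construction}. Then
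\[
W(k,\Delta)\ge\gamma_c(G_0,w)-\gamma(G_0,w)>(1-\varepsilon)\frac{\log\Delta}k.
\]
Applying \eqref{eq:dual} to the weights $w/\gamma_c(G_0,w)$ gives
\[
P(k,\Delta)\le p(G_0)\le\frac1{\gamma_c(G_0,w)}<\frac k{(1-\varepsilon)\log\Delta}.\qedhere
\]
\end{proof}

\end{document}
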